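\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bm}{\mathbf m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}

\begin{document}
\title[Hua operators and the Miatello--Wallach conjecture]
{Hua operators, Poincar\'e series and counterexamples to the
Miatello--Wallach conjecture on bounded symmetric domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega=G/K$ be an irreducible bounded symmetric domain of rank at least two and $\Gamma$ an arithmetic group containing a transvection, for instance a Siegel modular group. We construct $\Gamma$-invariant sections of a homogeneous line bundle which are eigenfunctions of all invariant differential operators and grow exponentially at a cusp. This disproves the conjecture of Miatello and Wallach that moderate growth is automatic in higher rank. The sections solve a second order system of Hua type. For the Hua system proper we show that moderate growth is automatic when $\Gamma$ has, in addition, rational rank one.
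\end{abstract}

\maketitle


\section{Introduction}

Let $\Gamma$ be an irreducible lattice in a semisimple Lie group $G$. An automorphic form is a smooth function on $\Gamma\backslash G$ which is $K$-finite, $Z(\fg)$-finite and of moderate growth. For $SL_2(\mathbb Z)$ the last condition cannot be omitted, as the $j$-function and the Poincar\'e series of Niebur \cite{Niebur} show. For holomorphic Siegel modular forms of degree at least two it can be omitted; this is the Koecher principle \cite{Koecher}. Miatello and Wallach \cite{MW} constructed exponentially growing Poincar\'e series on groups of real rank one, and conjectured that the Koecher principle is a general feature of higher rank:

\smallskip
\emph{If $G$ has real rank at least two, then every $K$-finite and $Z(\fg)$-finite smooth function on $\Gamma\backslash G$ has moderate growth.}
\smallskip

\noindent They confirmed this for the groups $SO(n,1)$ over number fields. Miller and Trinh \cite{MT}, to whom we refer for the history, proved part of the conjecture for spherical eigenfunctions on $SL_3(\mathbb Z)\backslash SL_3(\mathbb R)$ which satisfy an exponential bound. To our knowledge no counterexample has been given. We shall show that the conjecture is false, already for $Sp_4(\mathbb Z)$.

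The difficulty in higher rank is that a candidate has to satisfy several independent differential equations. We handle it with a system resembling those in the theory of Hua operators \cite{JK}, in the form given to it for line bundles by Koufany and Zhang \cite{KZ}. They project the second covariant derivative of a section, formed with the invariant Cauchy--Riemann operator $\bar D$, onto a $K$-component. The resulting system has order two and a computable radial part, and yet it implies the eigenvalue equations for \emph{all} invariant operators. We use a different projection and take the radial part along horospheres. Here is a more precise description.

Let $\Omega=G/K$ be an irreducible bounded symmetric domain of rank $r\ge2$ and genus $p$, and let $E_\nu$ be the homogeneous line bundle of weight $\nu$. We keep the trace $\Delta$ of the Hua operator, and replace its other components by the component $\mathcal Q$ of $\bar D^2$ of signature $(1,1)$. The solutions of
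$$\mathcal QF=0,\qquad \Delta F=s(s+\nu-p+1)F$$
are joint eigenfunctions (Proposition \ref{joint}). Suppose that $\Gamma$ is arithmetic and contains a transvection. At the corresponding cusp the radial part of the system is a single Kummer equation. Its regular solution, multiplied by a holomorphic Jacobi cusp form, can be summed over $\Gamma$. We prove (Theorem \ref{main}) that for $\re s>p-1-\nu/2$, $s\ne0,-1,\dots$, this gives an infinite-dimensional space of $\Gamma$-invariant solutions in which no nonzero element has moderate growth. In fact the solutions obey no common growth bound at all (Corollary \ref{nobound}). Every irreducible domain of rank at least two carries such groups $\Gamma$.

The Hua system of \cite{KZ} behaves differently. If $\Gamma$ has in addition rational rank one, we prove that all its $\Gamma$-invariant solutions have moderate growth (Theorem \ref{koecher}). Our counterexamples have a nontrivial one-dimensional $K$-type. We make no claim about $K$-invariant functions, or about $SL_n(\mathbb Z)$.

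The paper is organized as follows. In \S2 we describe the cusps, and in \S3 the line bundles and Jacobi forms. The Hua operators and the main theorem are in \S4. We compute the radial part in \S5 and prove the theorem in \S6. The example of $Sp_4(\mathbb Z)$ is written out in \S7. The Hua system proper is treated in \S8, and the excluded values of $s$ in \S9.

Some related work should be pointed out. For $Sp_4(\mathbb R)$, radial equations of Fourier--Jacobi type were solved by Hirano \cite{Hirano} in his study of local multiplicities. The height function $t$ used below and its Eisenstein series occur in the work of Kohnen and Skoruppa \cite{KS}. The passage from a growing local solution to a Poincar\'e series is that of \cite{Niebur,MW}. The limits of the Koecher principle for higher coherent cohomology were studied by Lan \cite{Lan}.

\section{Bounded symmetric domains and their cusps}

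We use the Jordan triple notation of \cite{KZ}. Thus $\Omega\subset V$ is irreducible of rank $r\ge2$, with multiplicities $a,b$ and genus $p=(r-1)a+b+2$. The group $G$ is connected and simple with finite center, and $\Omega=G/K$. The Jordan operators are written $D(u,\bar v)$, and $\langle u,v\rangle=\frac1p\tr D(u,\bar v)$.

Fix a minimal tripotent $c$, with Peirce decomposition $V=V_2\oplus V_1\oplus V_0$. Then $V_2=\mathbb Cc$ and $\dim V_1=p-2$. The nonzero multiples of the elements of $Kc$ are the vectors of \emph{rank one}.

By the Hua--Schmid decomposition \cite{FK}, the symmetric powers
$$S^kV=\bigoplus_{|\bm|=k}S_\bm,\qquad \bm=(m_1\ge\dots\ge m_r\ge0),$$
are sums of pairwise inequivalent irreducible $K$-modules. We write $\pi_\bm$ for the projections. The summand $S_{(k)}$ is spanned by the $v^{\otimes k}$ with $v$ of rank one. The ideal of the cone of rank one vectors is therefore $\bigoplus_{m_2>0}S_\bm^*$. This cone is a highest weight orbit, so by Kostant's theorem its ideal is generated by its quadrics $S_{(1,1)}^*$; see \cite{LT}.

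\subsection{The Siegel realization}
The following facts are standard \cite{WK}, \cite[Ch.~III]{Satake}. The partial Cayley transform of $c$ identifies $\Omega$ with a domain
$$\{(\zeta,w,\tau)\in\mathbb C\times V_1\times(\Omega\cap V_0):\ t>0\},\qquad t=\im\zeta-\ell_\tau(w),$$
where $\ell_\tau$ is a real quadratic form on $V_1$. It sends $0$ to $o=(i,0,0)$, and its differential at $0$ preserves the three Peirce spaces.

The real translations $\zeta\mapsto\zeta+x$ form a subgroup $\exp(xN)$ of $G$, where $N\in\fg$ is a long root vector. The normalizer $P$ of $\mathbb RN$ is a maximal parabolic subgroup and is transitive on $\Omega$. There is a positive character $\chi$ of $P$ with
\begin{equation}\label{chi}
\Ad(g)N=\chi(g)N,\qquad t(gz)=\chi(g)t(z),\qquad g\in P.
\end{equation}
In particular the vector field $\partial_\zeta$ has rank one everywhere, since it does at $o$.

The dilations $\delta_y(\zeta,w,\tau)=(y\zeta,y^{1/2}w,\tau)$ lie in $P$. They define a grading $\fg=\bigoplus_{j=-2}^2\fg_j$, with $\Ad(\delta_y)=y^{j/2}$ on $\fg_j$. The nilradical $\fn=\fg_1\oplus\fg_2$ of $P$ is a Heisenberg algebra of dimension $2p-3$ with center $\fg_2=\mathbb RN$. The group $\exp\fn$ acts by maps of the form $(\zeta+\alpha(w,\tau),w+\beta(\tau),\tau)$. It is transitive on each set where $t$ and $\tau$ are constant.

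Write the Bergman kernel on the diagonal, in these coordinates, as $h^{-p}$. The elements of $\exp\fn$ have Jacobian $1$ and $\delta_y$ has Jacobian $y^{p/2}$. Hence
\begin{equation}\label{h}
h=t\,h_0(\tau)
\end{equation}
for a positive function $h_0$. We use the metric $\omega_{i\bar j}=-\partial_i\bar\partial_j\log h$. It agrees with $\langle\cdot,\cdot\rangle$ at the origin, and its determinant is a constant multiple of $h^{-p}$.

\begin{lemma}\label{orbit}
We have $\Ad(G)N\cap\fn\subset\mathbb RN$.
\end{lemma}

\begin{proof}
Let $\lambda$ be the Killing pairing with a generator of the center of $\mathfrak k$. The orbit $\mathcal O=\Ad(G)N=\mathbb R_+\Ad(K)N$ spans $\fg$, and $\lambda$ is $K$-invariant. So $\lambda$ has no zero on $\mathcal O$. Suppose that $v\in\mathcal O\cap\fn$ has a nonzero component in $\fg_1$. Then $\mathcal O$ contains the line $\Ad(\exp\fg_1)v=v+\mathbb RN$. Since $\lambda(N)\ne0$, the form $\lambda$ has a zero on this line, a contradiction.
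\end{proof}

\subsection{Arithmetic groups}
A \emph{transvection} is a conjugate of $\exp(\pm N)$. Throughout the paper, $G$ is the identity component of the real points of an algebraic group over $\mathbb Q$, and
\begin{equation}\label{hyp}
\Gamma\subset G\ \text{ is an arithmetic subgroup containing a transvection.}
\end{equation}
This holds whenever the rational rank equals $r$. So it holds for suitable groups on every $\Omega$, and for all groups commensurable with $Sp_{2r}(\mathbb Z)$.

After a conjugation we may assume that $\exp N$ generates $\Gamma\cap\exp(\mathbb RN)$. Then $N$, $\fn$ and $P$ are rational, and $\Gamma$ preserves a lattice $\Lambda\subset\fg_{\mathbb Q}$ containing $N$. The group $\Gamma_P=\Gamma\cap P$ normalizes $\exp(\mathbb ZN)$. By \eqref{chi} it therefore fixes $N$ and $t$. It has infinite index in $\Gamma$ by the Borel density theorem.

The modulus of $P$ is $\chi^{p-1}$. Godement's criterion \cite{Borel} thus gives
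\begin{equation}\label{godement}
\sum_{\gamma\in\Gamma_P\backslash\Gamma}t(\gamma z)^\sigma<\infty,\qquad\sigma>p-1.
\end{equation}

Choose a $K$-invariant norm on $\fg$ with $|N|=1$, and put $|v|_{go}=|\Ad(g^{-1})v|$. By \eqref{chi} we have $t(z)=1/|N|_z$, and so
\begin{equation}\label{height}
t(\gamma z)=1/|\Ad(\gamma^{-1})N|_z .
\end{equation}
The vectors $\Ad(\gamma^{-1})N$, $\gamma\in\Gamma_P\backslash\Gamma$, are distinct points of $\Lambda$. (This makes \eqref{godement} elementary for $\sigma>\dim\fg$, which would be enough for a counterexample.) It follows from \eqref{height} that there are constants $C,A$ with
\begin{equation}\label{distortion}
t(\gamma z)\le Ce^{A\,d(o,z)}\,t(\gamma o),\qquad t(\gamma o)\le C,
\end{equation}
for all $\gamma\in\Gamma$ and $z\in\Omega$. Here $d$ is the invariant distance.

\begin{lemma}\label{ray}
Fix $(w_0,\tau_0)$. There is a geodesic ray $z_y$, $y\ge1$, with $w=w_0$, $\tau=\tau_0$, $t=y$ and $d(o,z_y)=O(1+\log y)$, such that
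$$t(\gamma z_y)\le C\min\{1,\ y\,t(\gamma o)\},\qquad\gamma\in\Gamma\setminus\Gamma_P,\quad y\ge1 .$$
\end{lemma}

\begin{proof}
Take $z_y=n\,\delta_y(i,0,\tau_0)$ with a suitable $n\in\exp\fn$. Let $v=\Ad(\gamma^{-1})N$ and $v'=\Ad(n^{-1})v$. Then $|v|_{z_y}$ is comparable with $|\Ad(\delta_y^{-1})v'|$, uniformly in $v$ and $y$. For $y\ge1$ the grading gives
$$|v|_{z_y}\ge C^{-1}y^{-1}|v|,\qquad |v|_{z_y}\ge C^{-1}\dist(v,\fn).$$
For the second inequality we used that $\Ad(n)$ preserves $\fn$. If $\gamma\notin\Gamma_P$, then $v\notin\fn$ by Lemma \ref{orbit}. Since $\fn$ is rational, the points of $\Lambda\setminus\fn$ stay at a positive distance from $\fn$. Now apply \eqref{height}.
\end{proof}

\section{Line bundles and Jacobi forms}

Let $J_g$ be the Jacobian of $g\in G$. Let $\nu$ be a positive integer for which $J_g^{\nu/p}$ is defined as a cocycle on $G$, for example $\nu\in p\mathbb Z$. Sections of $E_\nu$ are functions on $\Omega$, with the action and the invariant pointwise norm
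$$(F|g)(z)=J_g(z)^{\nu/p}F(gz),\qquad \|F\|(z)=h(z)^{\nu/2}|F(z)|.$$
A section has \emph{moderate growth} if $\|F\|(z)\le Ce^{A\,d(o,z)}$ for some $C$ and $A$.

Let $\mathbb D_\nu$ be the algebra of invariant differential operators on $E_\nu$. The lift $\tilde F(g)=(F|g)(o)$ transforms by a character of $K$, and $Z(\fg)$ acts on such functions through $\mathbb D_\nu$. Also $|\tilde F(g)|$ is a constant multiple of $\|F\|(go)$. Hence a $\Gamma$-invariant joint eigenfunction of $\mathbb D_\nu$ which is not of moderate growth is a counterexample to the Miatello--Wallach conjecture.

We assume that
\begin{equation}\label{cusp}
\text{there is a holomorphic $\Gamma$-invariant section $f\ne0$ with $\|f\|$ bounded.}
\end{equation}
Any nonzero holomorphic cusp form of weight $\nu$ will do. These exist for all large multiples $\nu$ of a suitable integer \cite{BB}.

For $m\ge1$ let $\mathcal J_m$ be the space of holomorphic $\Gamma_P$-invariant sections of the form $\Phi=\phi(w,\tau)e^{2\pi im\zeta}$ with $\|\Phi\|$ bounded. These are the Jacobi forms we need. By \eqref{h},
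\begin{equation}\label{normphi}
\|\Phi\|=\varphi(w,\tau)\,t^{\nu/2}e^{-2\pi mt},\qquad \varphi=h_0^{\nu/2}|\phi|\,e^{-2\pi m\ell_\tau(w)} .
\end{equation}
For fixed $(w,\tau)$ the height $t$ takes all positive values. Putting $t=1$, we see that $\varphi$ is bounded.

\begin{lemma}\label{jacobi}
The space $\mathcal J_m$ is nonzero for infinitely many $m$.
\end{lemma}

\begin{proof}
Expand $f=\sum_{m\in\mathbb Z}\Phi_m$ in a Fourier series in $\zeta$, so that
$$\Phi_m=\int_0^1\bigl(f|\exp xN\bigr)\,e^{-2\pi imx}\,dx .$$
Then $\|\Phi_m\|\le\sup\|f\|$, and $\Phi_m$ is $\Gamma_P$-invariant because $\Gamma_P$ centralizes $N$. Letting $t\to\infty$ in \eqref{normphi} shows that $\Phi_m=0$ for $m\le0$. For $m\ge1$ we have $\Phi_m\in\mathcal J_m$.

If only finitely many $\Phi_m$ were nonzero, we would have $\|f\|\le Ct^{\nu/2}$. Then $\|f\|(z)\le Ct(\gamma z)^{\nu/2}$ for all $\gamma\in\Gamma$. But $\inf_\gamma t(\gamma z)=0$, because the series \eqref{godement} has infinitely many terms. So $f$ would vanish.
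\end{proof}

\section{Hua operators}

Let $E$ be a Hermitian holomorphic bundle over $\Omega$. The invariant Cauchy--Riemann operator $\bar D$ sends a section of $E$ to a section of $E\otimes T^{1,0}$, by raising the index of $\bar\partial$ with the metric. In a holomorphic frame it acts on each component separately. Its own components $\bar D^i$ commute, so $\bar D^kF$ is a symmetric tensor \cite{EP}.

Let $\mathcal D$ be the $(1,0)$-part of the Chern connection $\nabla$. The Hua operator $\mathcal H$ of \cite{KZ} is $\mathcal D\bar D$ followed by the bracket $u\otimes\bar v\mapsto D(u,\bar v)$. At the origin, in an orthonormal basis of $V$,
\begin{equation}\label{hua}
\mathcal HF=\sum_{i,j}\nabla_j\nabla_{\bar i}F\;D(e_i,\bar e_j).
\end{equation}
Its normalized trace is the elliptic operator
\begin{equation}\label{laplace}
\Delta F=\tfrac1p\tr\mathcal HF=-\bar D^*\bar DF=h^{p-\nu}\sum_j\partial_j\bigl(h^{\nu-p}\,\bar D^jF\bigr).
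\end{equation}
We pair it with the invariant second order operator
$$\mathcal QF=\pi_{(1,1)}\bar D^2F ,$$
and consider, for $s\in\mathbb C$, the system
\begin{equation}\label{system}
\mathcal QF=0,\qquad \Delta F=\mu F,\qquad \mu=s(s+\nu-p+1).
\end{equation}

\begin{proposition}\label{joint}
Every solution of \eqref{system} is a joint eigenfunction of $\mathbb D_\nu$. The eigenvalues depend only on $\mu$ and $\nu$.
\end{proposition}

\begin{proof}
We work in the bounded realization. There the projections $\pi_\bm$ are constant, because the differentials of the elements of $G$ lie in the complexification of $K$. The equation $\mathcal QF=0$ says that $q(\bar D)F=0$ for all polynomials $q\in S_{(1,1)}^*$. As the $\bar D^i$ commute, the same holds for all $q$ in the ideal they generate. By \S2 this means that
$$\pi_\bm\bar D^{|\bm|}F=0\qquad\text{whenever } m_2>0 .$$

Consider the operators of Shimura \cite{Shimura},
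$$\mathcal L_\bm=(\pi_\bm\bar D^{|\bm|})^*(\pi_\bm\bar D^{|\bm|})\in\mathbb D_\nu .$$
Normalize principal symbols so that $-\Delta$ has symbol $|\xi|^2$. Then $\mathcal L_\bm$ has symbol $|\pi_\bm\xi^{\otimes|\bm|}|^2$. By Schur's lemma these symbols form a basis of the $K$-invariant polynomials in $\xi,\bar\xi$. So every operator in $\mathbb D_\nu$ of order less than $2k$ is a combination of the $\mathcal L_\bm$ with $|\bm|<k$. This applies to
$$(-\Delta)^k-\sum_{|\bm|=k}\mathcal L_\bm .$$
Let $\mathcal I$ be the span of the $\mathcal L_\bm$ with $m_2>0$. Induction on $k$ gives $\mathcal L_{(k)}\in\mathbb C[\Delta]+\mathcal I$, and hence $\mathbb D_\nu=\mathbb C[\Delta]+\mathcal I$. Since $\mathcal I$ annihilates $F$, the proposition follows.
\end{proof}

Let $\mathcal E_{s,\nu}(\Gamma)$ be the space of $\Gamma$-invariant solutions of \eqref{system}. We can now state the main result. It is proved in the next two sections.

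\begin{theorem}\label{main}
Let $\Omega$ be irreducible of rank at least two, and let $\Gamma$ and $\nu$ satisfy \eqref{hyp} and \eqref{cusp}. Suppose that
$$\re s>p-1-\frac\nu2,\qquad s\notin\{0,-1,-2,\dots\}.$$
Then there is a linear map
$$\mathcal P_s:\ \bigoplus_{m\ge1}\mathcal J_m\longrightarrow\mathcal E_{s,\nu}(\Gamma)$$
such that $\mathcal P_s\Phi$ is not of moderate growth for any $\Phi\ne0$. Its image is infinite-dimensional and consists of joint eigenfunctions of $\mathbb D_\nu$, all with the same eigenvalues. In particular the Miatello--Wallach conjecture fails for $\Gamma\backslash G$.
\end{theorem}

\section{The radial part of the system}

The radial variable is the height $t$. The point of the following computation is that $\bar D(1/t)$ is holomorphic and has rank one.

\begin{proposition}\label{radial}
Let $\Phi=\phi(w,\tau)e^{2\pi im\zeta}$ be holomorphic, and let $\psi$ be a smooth function on $(0,\infty)$. Then $F=\Phi\,\psi(t)$ satisfies $\mathcal QF=0$ and
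\begin{equation}\label{ode}
\Delta F=\Phi\,\bigl[t^2\psi''+(\nu-p+2)\,t\psi'-4\pi m\,t^2\psi'\bigr].
\end{equation}
\end{proposition}

\begin{proof}
Put $\Psi=-\log h$. Since $\omega_{i\bar j}=\partial_i\bar\partial_j\Psi$, we have $\bar D(\partial_\zeta\Psi)=\partial_\zeta$. By \eqref{h}, and because $\partial_\zeta t=1/2i$, we also have $\partial_\zeta\Psi=i/2t$. Thus
\begin{equation}\label{key}
\bar D(1/t)=-2i\,\partial_\zeta,\qquad \bar Dt=2i\,t^2\,\partial_\zeta .
\end{equation}
Write $\psi(t)=\theta(1/t)$. Both $\Phi$ and the vector field $\partial_\zeta$ are holomorphic, so
\begin{equation}\label{powers}
\bar D^kF=(-2i)^k\,\Phi\,\theta^{(k)}(1/t)\;\partial_\zeta^{\otimes k}.
\end{equation}
As $\partial_\zeta$ has rank one, $\bar D^2F$ takes its values in $S_{(2)}$. Hence $\mathcal QF=0$.

The factor $h_0$ does not depend on $\zeta$. So \eqref{laplace} and \eqref{key} give
$$\Delta F=t^{p-\nu}\,\partial_\zeta\bigl(2i\,t^{\nu-p+2}\,\psi'\,\Phi\bigr).$$
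Inserting $\partial_\zeta t=1/2i$ and $\partial_\zeta\Phi=2\pi im\Phi$, we obtain \eqref{ode}.
\end{proof}

Taking $\Phi=1$, we see that $t^s$ solves \eqref{system}. So the eigenvalues in Proposition \ref{joint} are those of this power function.

Now let $m\ge1$, and substitute $\psi=t^su(x)$ with $x=4\pi mt$. The equation $\Delta F=\mu F$ becomes Kummer's equation
$$xu''+(\kappa-x)u'-su=0,\qquad \kappa=2s+\nu-p+2 .$$
If $\re s>p-1-\nu/2$, then $\re\kappa>p$, and we may take the solution that is regular at $0$:
\begin{equation}\label{seed}
F_\Phi=\Phi\;t^s\,{}_1F_1(s;\kappa;4\pi mt),\qquad \Phi\in\mathcal J_m .
\end{equation}
This is a $\Gamma_P$-invariant solution of \eqref{system}.

Put $\sigma=\re s+\nu/2$, so that $\sigma>p-1$. The function $\varphi$ in \eqref{normphi} is bounded. Hence for every $T$ there is a constant $C_T$ with
\begin{equation}\label{small}
\|F_\Phi\|\le C_T\,t^\sigma\qquad\text{on }\{t\le T\}.
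\end{equation}
On the other hand, if $s\ne0,-1,\dots$, then
$${}_1F_1(s;\kappa;x)\sim\frac{\Gamma(\kappa)}{\Gamma(s)}\,e^xx^{s-\kappa},\qquad x\to+\infty .$$
So for fixed $(w,\tau)$, and with a constant $C_{s,m}>0$,
\begin{equation}\label{large}
\|F_\Phi\|=\bigl(C_{s,m}+o(1)\bigr)\,\varphi(w,\tau)\,t^{p-2-\nu/2}e^{2\pi mt},\qquad t\to\infty .
\end{equation}

\section{Poincar\'e series}

\begin{proof}[Proof of Theorem \ref{main}]
For $\Phi\in\mathcal J_m$ define
\begin{equation}\label{poincare}
\mathcal P_s\Phi=\sum_{\gamma\in\Gamma_P\backslash\Gamma}F_\Phi|\gamma ,
\end{equation}
and extend this linearly to the direct sum.

We first check convergence. We have $\|F_\Phi|\gamma\|(z)=\|F_\Phi\|(\gamma z)$. If $z$ stays in a compact set, then by \eqref{distortion} all the heights $t(\gamma z)$ are bounded by one number $T$, and $t(\gamma z)\le Ct(\gamma o)$. By \eqref{small} and \eqref{godement} the series converges absolutely and locally uniformly.

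The sum is $\Gamma$-invariant. Each term solves the invariant system \eqref{system}, so the sum solves it in the sense of distributions. It is real analytic because $\Delta$ is elliptic. Thus $\mathcal P_s\Phi\in\mathcal E_{s,\nu}(\Gamma)$.

Next we determine the growth. Let $\Phi=\Phi_1+\dots+\Phi_M$ with $\Phi_m\in\mathcal J_m$ and $\Phi_M\ne0$. Choose $(w_0,\tau_0)$ where the function $\varphi_M$ attached to $\Phi_M$ does not vanish. Let $z_y$ be the ray of Lemma \ref{ray}. For $\gamma\notin\Gamma_P$ the heights $t(\gamma z_y)$ are bounded independently of $\gamma$ and $y$. So \eqref{small} applies to these terms, and for each $m$ we get
$$\sum_{\Gamma_P\gamma\ne\Gamma_P}\|F_{\Phi_m}\|(\gamma z_y)\le Cy^\sigma\sum_{\gamma\in\Gamma_P\backslash\Gamma}t(\gamma o)^\sigma=O(y^\sigma).$$
The terms belonging to the trivial coset are described by \eqref{large}, and the one with $m=M$ dominates. Therefore
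$$\|\mathcal P_s\Phi\|(z_y)\sim C_{s,M}\,\varphi_M(w_0,\tau_0)\;y^{p-2-\nu/2}e^{2\pi My},\qquad y\to\infty .$$
Since $d(o,z_y)=O(1+\log y)$, the section $\mathcal P_s\Phi$ is not of moderate growth.

In particular $\mathcal P_s$ is injective. Its image is infinite-dimensional by Lemma \ref{jacobi}, and it consists of joint eigenfunctions by Proposition \ref{joint}.
\end{proof}

The conjecture cannot be repaired by allowing exponential growth, or any other fixed rate of growth.

\begin{corollary}\label{nobound}
Under the assumptions of Theorem \ref{main}, let $W$ be any positive continuous function on $\Omega$. Then there is an $F\in\mathcal E_{s,\nu}(\Gamma)$ for which $\|F\|/W$ is unbounded.
\end{corollary}

\begin{proof}
With the topology of locally uniform convergence, $\mathcal E_{s,\nu}(\Gamma)$ is a Fr\'echet space. By interior elliptic estimates, the set $B=\{F:\|F\|\le W\}$ is compact. If the corollary were false, the space would be the union of the sets $kB$, $k\ge1$. By Baire's theorem it would be locally compact, and hence finite-dimensional. This contradicts Theorem \ref{main}.
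\end{proof}

\section{Siegel modular forms of degree two}

Let $\Gamma=Sp_4(\mathbb Z)$ act on the Siegel upper half space, whose points we write as
$$Z=X+iY=\begin{pmatrix}\tau&w\\ w&\zeta\end{pmatrix}.$$
Here $\tau$ is taken in the upper half plane rather than in the disc. We have $p=3$, and $\nu$ is the usual weight. The group $\Gamma_P$ is the integral Klingen parabolic subgroup, and
$$t=\frac{\det Y}{\im\tau},\qquad \frac1t=(Y^{-1})_{22}.$$
Up to constants, the components of $\bar D$ are the derivatives in the entries of $Y^{-1}$ with $Z$ held fixed, and $\mathcal Q$ is their determinant. This makes the equation $\mathcal QF=0$ of Proposition \ref{radial} evident.

Take for $f$ Igusa's cusp form of weight $10$. Its first Fourier--Jacobi coefficient is the Jacobi cusp form $\phi_{10,1}$ of index one \cite{EZ}. Theorem \ref{main} and its proof give the following explicit counterexample.

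\begin{corollary}
For $\re s>-3$ and $s\ne0,-1,-2$, the series
$$F=\sum_{\gamma\in\Gamma_P\backslash Sp_4(\mathbb Z)}\Bigl(\phi_{10,1}(\tau,w)\,e^{2\pi i\zeta}\;t^s\,{}_1F_1(s;2s+9;4\pi t)\Bigr)\Big|_{10}\gamma$$
is real analytic and modular of weight $10$. It is an eigenfunction of all invariant differential operators, with $\Delta F=s(s+8)F$. If $\tau$, $w$ and $\re\zeta$ are fixed and $\phi_{10,1}(\tau,w)\ne0$, then
$$(\det Y)^5|F(Z)|\sim C\,t^{-4}e^{2\pi t},\qquad t\to\infty,$$
with $C>0$.
\end{corollary}

\section{The Koecher principle for the Hua system}

We turn to the Hua system itself,
\begin{equation}\label{huasystem}
\mathcal HF=\eta F\,\mathrm{Id},\qquad \eta\in\mathbb C .
\end{equation}
On tube domains, and for generic parameters, its solutions are the Poisson transforms of hyperfunctions on the Shilov boundary \cite{KZ}. We show that it contains an equation tangent to the horospheres, which rules out the growth found above. Degenerate elliptic operators of this kind go back to Kor\'anyi and Malliavin \cite{KM}.

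\begin{theorem}\label{koecher}
Let $\Gamma$ satisfy \eqref{hyp} and have rational rank one. Then every $\Gamma$-invariant solution of \eqref{huasystem} has moderate growth.
\end{theorem}

\begin{proof}
All proper rational parabolic subgroups are of the same type as $P$. By reduction theory \cite{Borel2}, $\Gamma\backslash\Omega$ is the union of a compact set and the images of finitely many cusp regions $\{t\ge1\}$. Each level set of each such height is compact modulo the corresponding group $\Gamma_P$. In view of \eqref{distortion}, it is enough to bound $\|F\|$ on $\{t\ge1\}$ by a power of $t$. Put
$$M(x)=\max_{t=e^x}\|F\|^2,$$
and fix a number $A>(\nu p-2\re\eta)/a$. We claim that $M(x)\le M(0)e^{Ax}$ for $x\ge0$.

Suppose this fails at $x_1>0$. Choose a smooth function $\rho$ on $[0,x_1+1]$ with $\rho'\ge A$ and $\rho(x)=Ax$ on $[0,x_1]$. If $\rho(x_1+1)$ is large enough, then $\|F\|^2e^{-\rho(\log t)}$ has a positive local maximum at some point. Translating by an element of $P$, and shifting $\rho$ accordingly, we may assume that this point is $o$.

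Since $r\ge2$, there is a minimal tripotent $c'$ orthogonal to $c$. The operator $D(c',\bar c')$ is nonnegative and has trace $p$. It preserves $V_2$, $V_1$ and $V_0$, vanishes on $V_2$, and has trace $a$ on $V_1$. Choose an orthonormal eigenbasis $e_j$ adapted to these spaces, with eigenvalues $\lambda_j$. At the point $o$ put
$$L=\sum_j\lambda_j\partial_j\bar\partial_j .$$

We apply \eqref{huasystem} to $c'$ and take the inner product with $c'$. In \eqref{hua} we use the identity $\langle D(e_i,\bar e_j)c',c'\rangle=\langle D(c',\bar c')e_i,e_j\rangle$. The result is
$$\sum_j\lambda_j\nabla_j\nabla_{\bar j}F=\eta F .$$
The curvature of $E_\nu$ gives $\nabla_{\bar j}\nabla_jF=\nabla_j\nabla_{\bar j}F-\nu F$. Dropping the nonnegative gradient terms, we get
$$L\|F\|^2\ge(2\re\eta-\nu p)\|F\|^2 .$$

At $o$ the differential of $t$ vanishes on $V_1\oplus V_0$, and so on every $e_j$ with $\lambda_j>0$. Because $o$ is a maximum point, the differential of $\|F\|^2$ vanishes on these $e_j$ as well. Hence
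$$L\log\|F\|^2\ge2\re\eta-\nu p,\qquad L\,\rho(\log t)=\rho'\,L\log t .$$
For $e_j\in V_0$ we have $\partial_j\bar\partial_j\log t=0$, since $t(i,0,\tau)=1$. For $e_j\in V_1$ we have $\partial_j\bar\partial_j\log t=-1$, by \eqref{h}. So $L\log t=-a$. At the maximum we conclude that
$$0\ge L\bigl(\log\|F\|^2-\rho(\log t)\bigr)\ge2\re\eta-\nu p+aA>0 ,$$
a contradiction.
\end{proof}

An example is the integral special unitary group of the form
$$|x_1|^2-|x_2|^2+|x_3|^2-3|x_4|^2$$
over $\mathbb Q(i)$. The form has Witt index one, since $3$ is not a norm. So Theorems \ref{main} and \ref{koecher} both apply to this lattice in $SU(2,2)$. We do not know whether Theorem \ref{koecher} holds in higher rational rank.

\section{Relative discrete series}

It remains to consider the values $s=-j$ excluded in Theorem \ref{main}. There the series \eqref{poincare} still converges, but it produces automorphic forms in the usual sense.

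\begin{proposition}
Let $j$ be an integer with $0\le j<\nu/2-p+1$, and let $\Phi\in\mathcal J_m$. Then $F=\mathcal P_{-j}\Phi$ has moderate growth and satisfies
$$\bar D^{j+1}F=0,\qquad \mathcal QF=0,\qquad \Delta F=-j(\nu-p+1-j)F .$$
\end{proposition}

\begin{proof}
The Kummer series in \eqref{seed} terminates. So $F_\Phi$ is the product of $\Phi$ and a polynomial of degree at most $j$ in $1/t$, and \eqref{powers} gives $\bar D^{j+1}F_\Phi=0$. By \eqref{normphi}, the bound \eqref{small} now holds for all $t>0$ with a single constant. Moderate growth of the sum follows from \eqref{distortion} and \eqref{godement}. The equations pass to the sum as in \S6.
\end{proof}

These are the equations satisfied by the nearly holomorphic sections in the relative discrete series of signature $(j,0,\dots,0)$; see \cite{Zhang} and \cite{KZ}. Thus, within the half plane of convergence, the Poincar\'e series of a nonzero Jacobi form has moderate growth exactly at these finitely many parameters.

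\end{document}
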